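\documentclass{article}
\usepackage[british]{babel}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Picent}{Picent}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ad}{ad}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\La}{\Lambda}
\newcommand{\ep}{\epsilon}
\newcommand{\one}{\mathbf{1}}

\title{Picard groups of $2$-blocks with abelian defect groups}
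\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the Picard group, over a sufficiently large complete discrete valuation ring, of every $2$-block with abelian defect groups, with no restriction on the rank. Each such block is shown to be Morita equivalent to exactly one member of an explicit family built from abelian $2$-groups, $SL_2(2^n)$ and $J_1$. Every Morita equivalence within this family comes from a group isomorphism and a linear character. It follows that all Morita equivalences between principal $2$-blocks with abelian defect groups have linear source.
\end{abstract}

\section{Introduction}

Throughout, $\cO$ is a complete discrete valuation ring of characteristic zero, with uniformiser $\pi$, field of fractions $K$ and algebraically closed residue field $k$ of characteristic $2$. We take $\cO$ to be sufficiently large: it may be replaced by a finite extension depending on the groups in question. For a block $B$ of $\cO G$, with $G$ finite, $\Pic(B)$ is the group of isomorphism classes of invertible $B$-$B$-bimodules, $\cL(B)$ is the subgroup of those with linear source, and $\Picent(B)$ is the subgroup fixing every irreducible character. The systematic study of these groups began in~\cite{bkl}. They are finite by~\cite{eis}, but have been calculated in few cases.

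Eaton and Livesey~\cite{el20} found $\Pic(B)$ for the $2$-blocks with abelian defect groups of rank at most three, and for some further families. They excluded the principal block of $J_1$, for which they quote unpublished work of Eisele. Later, $\Pic(B)=\cL(B)$ was proved for normal abelian defect groups with abelian inertial quotient~\cite{liv}, and for normal defect groups in odd characteristic and, under a restriction on the defect group, in characteristic $2$~\cite{lm1}. Principal blocks with TI defect groups and cyclic inertial quotient are treated in~\cite{mar}.

The Morita equivalence classes of $2$-blocks with abelian defect groups have so far been listed for rank at most four~\cite{el24}, for $(C_2)^5$~\cite{ard}, for defect groups with no direct factor $C_2$~\cite{zz}, and for special inertial quotients, such as those of prime order~\cite{zhz}. Our aim is to solve both problems for all abelian $2$-groups. The two are linked, since the classification uses the Picard groups.

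Let $N=P\times S_1\times\dots\times S_l$, where $l\geq0$, $P$ is an abelian $2$-group, and each $S_i$ is $J_1$ or $SL_2(2^n)$ for some $n\geq2$. Identify $\Out(N)$ with the subgroup of $\Aut(N)$ generated by $\Aut(P)$, the field automorphisms and the permutations of equal factors. For $E\leq\Out(N)$ of odd order and $\alpha\in H^2(E,k^\times)$, form the crossed product
\[A(N,E,\alpha)=\bigoplus_{g\in E}B_0(\cO N)u_g,\qquad u_gxu_g^{-1}=g(x),\quad u_gu_h=\alpha(g,h)u_{gh},\]
where $B_0$ denotes the principal block and $k^\times$ is viewed inside $\cO^\times$. This is a block of $N\rtimes\tilde E$ for an odd order central extension $\tilde E$ of $E$. We call it a \emph{standard block}.

\begin{thm}\label{main}
Let $B$ be a $2$-block of a finite group with abelian defect group $D$.
\begin{enumerate}[(i)]
\item $B$ is Morita equivalent to a standard block $A=A(N,E,\alpha)$, where $D$ is isomorphic to a Sylow $2$-subgroup of $N$. The triple $(N,E,\alpha)$ is unique up to isomorphism.
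\item $\Pic(B)\cong\Pic(A)=\cL(A)$, and there is an exact sequence
\[1\to\Hom(E,k^\times)\to\Pic(A)\to\Hom(C_P(E),\cO^\times)\rtimes\big(N_{\Out(N)}(E)_\alpha/E\big)\to1,\]
where the subscript denotes the stabiliser of $\alpha$.
\end{enumerate}
\end{thm}

Theorem~\ref{thm:iso} describes the bimodules, and so determines the extension in (ii).

\begin{cor}\label{cor:principal}
Every Morita equivalence between principal $2$-blocks with abelian defect groups has linear source. In particular $\Pic(B)=\cL(B)$ for these blocks.
\end{cor}

\begin{rem}
Every case of~\cite[Theorem 1.1]{el20} is an instance of (ii), as is $\Pic(B_0(\cO J_1))=1$. Counting triples for $D=(C_2)^4$ and $(C_2)^5$ gives $16$ and $34$ classes, the known numbers (see~\cite{el24}). We have $\Picent(A)=1$ when $E=1$, but $\Picent$ need not be trivial for abelian defect groups in general~\cite{lm2}.
\end{rem}

\begin{rem}
For non-principal $B$ we do not prove that the equivalence in (i) has endopermutation source. So, as in~\cite{el20}, the assertion about sources concerns a representative of the Morita equivalence class. The existence statement in (i) depends on the classification of finite simple groups through~\cite{ekks}, and uses the preprint~\cite{hzz}. The results on standard blocks use neither.
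\end{rem}

Section~\ref{sec:standard} sets up notation and some Clifford theory. In Section~\ref{sec:orders} we filter the basic order of $B_0(\cO N)$ by a valuation and prove a vanishing theorem for the associated graded algebra. Section~\ref{sec:pic} finds all Morita equivalences between standard blocks, beginning with those with normal defect group. Section~\ref{sec:all} treats arbitrary blocks.

\section{Standard blocks}\label{sec:standard}

Write $A=A(N,E,\alpha)$, $A_1=B_0(\cO N)$ and $\hat E=\{cu_g:c\in k^\times,g\in E\}$. Primes refer to a second standard block $A'$.

An isomorphism $\psi:A_1'\to A_1$ is \emph{standard} if it is induced by $x\mapsto\lambda(x)\varphi(x)$, where $\lambda$ is a linear character of $N'$ and $\varphi:N'\to N$ is composed of an isomorphism $P'\to P$, a matching of equal simple factors and field automorphisms. The standard automorphisms of $A_1$ form the group $\Sigma=\Hom(P,\cO^\times)\rtimes\Out(N)$. It acts faithfully on the irreducible characters, and so embeds in $\Pic(A_1)$.

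An isomorphism $\sigma:A'\to A$ is \emph{standard} if it extends a standard $\psi$ and maps $\hat E'$ onto $\hat E$. The twisted bimodule $A_\sigma$ then has linear source, because this holds for its restriction to $N\times N'$, a subgroup of odd index.

\begin{lem}\label{lem:clifford}
Let $M$ be an invertible $A$-$A'$-bimodule whose restriction to $N\times N'$ has a summand $(A_1)_\psi$ with $\psi$ standard. Then $M\cong A_\sigma$ for a unique standard isomorphism $\sigma$ extending $\psi$.
\end{lem}

\begin{proof}
Identify $A_1'$ with $A_1$ via $\psi$, so that $E,E'\leq\Sigma$. The stabiliser in $E\times E'$ of the bimodule $A_1$ is the diagonal copy of $F=E\cap E'$. Since $|E||E'|$ is odd, $M$ is a summand of the bimodule induced from $A_1$. By Clifford theory the indecomposable summands correspond bijectively to the simple modules $\rho$ of $k_{\alpha/\alpha'}F$. The summand given by $\rho$ is free of rank $|E:F|\dim\rho$ over $A'$ and of rank $|E':F|\dim\rho$ over $A$. Invertibility forces both ranks to be $1$. So $E=E'$ and $\dim\rho=1$, and such $\rho$ correspond to the isomorphisms $\hat E'\to\hat E$ inducing the identity on $k^\times$ and on $E$.
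\end{proof}

We use the following facts about the principal blocks of $SL_2(2^n)$ and $J_1$, which can be read from their character tables and decomposition matrices~\cite{bur,fong}. The irreducible characters are real and of odd degree, and their central characters are congruent modulo $4$. The decomposition numbers are $0$ or $1$. The trivial module occurs in every irreducible character, and the other simple modules have even dimension.

\begin{lem}\label{lem:odd}
A Morita equivalence between $A$ and $A'$ matches the simple modules on which $N$ acts trivially with those on which $N'$ acts trivially.
\end{lem}

\begin{proof}
These are the simple modules of odd dimension. Any two symmetrising forms differ by a unit of the local ring $Z(A)$, and both blocks have characters of odd degree. Hence $\chi'(1)\equiv c\chi(1)\pmod\pi$ for corresponding characters, with a fixed unit $c$. The decomposition map is surjective, so the same congruence holds for simple modules.
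\end{proof}

As in~\cite{bkl,el20}, we rely on Weiss' criterion. For general $\cO$ see~\cite{msz}.

\begin{thm}[\cite{weiss}]\label{thm:weiss}
Let $Q$ be a normal subgroup of a finite $2$-group $T$ and $M$ an $\cO T$-lattice. If $M$ is free over $\cO Q$ and $M^Q$ is a permutation module, then $M$ is a permutation module.
\end{thm}

\section{Basic orders}\label{sec:orders}

Let $\La$ be a basic order of $A_1$, taken as the tensor product of $\cO P$ and basic orders for the $S_i$. When $N$ is simple we work over the unramified ring $W=W(k)$, and extend scalars afterwards.

Let $X$ be the set of irreducible characters, and let the $e_i$ be orthogonal primitive idempotents with sum $1$, where $e=e_0$ belongs to the trivial module. The \emph{support} $X_i\subseteq X$ consists of the characters involving the simple module $i$. The supports are distinct, and $X_0=X$. For $Y\subseteq X$ let $\ep_Y$ be the corresponding central idempotent of $K\La$. Put $\La_{ij}=e_i\La e_j$ and $R=\La_{00}$, so that $\La_{ii}$ is a local order in $K^{X_i}$.

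By coprime lifting of idempotents, the $e_i$ can be chosen to be permuted by the group $\Out_0(N)$ generated by $\Aut(P)$, the field automorphisms of odd order and the permutations of factors. Every odd order subgroup of $\Out(N)$ is conjugate into $\Out_0(N)$.

The order $\La$ is self-dual for the form $\tau=|N|^{-1}\sum_\chi\chi(1)\mathrm{tr}_\chi$. Inversion in the $S_i$, adjusted by an inner automorphism, gives an anti-automorphism $*$ fixing the centre and the $e_i$.

Let $v$ be the valuation of $K$ with $v(2)=1$. For $\chi\in X_i\cap X_j$ let $d^\chi_{ij}$ be the valuation of the ideal $\La_{ij}\La_{ji}\ep_\chi$; these are the symmetrised exponents of Plesken~\cite{ple}. If $\La_{ij}\La_{jh}\ep_\chi=c\La_{ih}\ep_\chi$, then applying $*$ gives
\begin{equation}\label{eq:triangle}
d^\chi_{ij}+d^\chi_{jh}=d^\chi_{ih}+2v(c).
\end{equation}
Extend $v$ to $K\La$ by giving a generator of $\La_{ij}\ep_\chi$ the value $d^\chi_{ij}/2$ and taking the minimum over all components. By (\ref{eq:triangle}) this defines a multiplicative filtration. Put $\Gamma=\gr\La$, an algebra over $\gr\cO=k[t]$.

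The lattice $\La$ has a basis which is orthogonal for $v$, and the $\tau$-dual basis is again orthogonal. Hence $\gr$ commutes with tensor products and $\Gamma$ is a symmetric $k[t]$-algebra. Also $\Gamma[t^{-1}]$ is a product of matrix algebras indexed by $X$.

The \emph{coordinates} of $SL_2(2^n)$ are its $n$ simple modules of dimension $2$. Those of $J_1$ are the simple modules of dimensions $56$, $56$, $76$ in its principal block. The coordinates of $N$ are those of its simple factors.

\begin{prop}\label{prop:order}
\begin{enumerate}[(a)]
\item $R$ is the group algebra of $P\times\prod_j\langle e-2\ep_{X_j}e\rangle$, where $j$ runs over the coordinates.
\item Each ring $\End_R(\La_{0i})$ is local.
\item $HH^1(\Gamma,\Gamma_g)=0$ for all $g\in\Out_0(N)$ of odd order, where Hochschild cohomology is taken over $k[t]$.
\end{enumerate}
\end{prop}

\begin{proof}[Reduction to the factors of $N$]
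Parts (a) and (b) pass to tensor products. As $\Gamma$ is symmetric and generically separable,
\[HH^1(\Gamma,\Gamma_g)\cong\Ext^1_{k[t]}(HH_0(\Gamma,\Gamma_{g^{-1}}),k[t]).\]
So (c) says that the twisted groups $HH_0$ are torsion-free. These are multiplicative in tensor products, and a cycle of $m$ factors permuted by $g$ contributes $HH_0$ of one factor twisted by $g^m$. It therefore suffices to treat $N=P$, $SL_2(2^n)$ and $J_1$, which we do in turn below.
\end{proof}

For simple $N$ with $n$ coordinates, define $\xi:X\to\{0,1\}^n$ by $\xi_j(\chi)=1$ if and only if $\chi\in X_j$.

\begin{lem}\label{lem:cube}
Suppose that $\xi$ is bijective and that $d^\chi_{0j}=1$ for all coordinates $j$ and all $\chi\in X_j$. Choose $x_j\in\La_{0j}\La_{j0}$ of valuation $1$ at each $\chi\in X_j$. Then the products $x_J=\prod_{j\in J}x_j$ form a basis of $R$. If $X_i$ is a face of the cube of codimension $m$, and $d^\chi_{0i}=m$ on $X_i$, then $\La_{0i}$ is a cyclic $R$-module.
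\end{lem}

\begin{proof}
As $k$ is infinite, there are $y\in\La_{0i}$ and $y'\in\La_{i0}$ of valuation $m/2$ at every $\chi\in X_i$. Let $J$ run over the subsets of the $n-m$ free coordinates of the face. The matrix of values of the $x_J$ on $X_i$ is triangular, with diagonal valuations $|J|$. So the determinant of the $\tau$-pairing between the $x_Jy$ and the $y'x_J$ has valuation $2\sum_J|J|+2^{n-m}(m-n)=0$. Hence the $x_Jy$ form a basis of $\La_{0i}$. The case $i=0$ is the first assertion.
\end{proof}

\subsection{Abelian $2$-groups}

Only (c) needs proof. First let $P=\langle u\rangle$, with characters $u\mapsto\zeta^\lambda$ for $0\leq\lambda<|P|$. The elements $f_m=\prod_{i<m}(u-\zeta^i)$, for $0\leq m<|P|$, form a basis of $\cO P$. The value $f_m(\zeta^\lambda)$ is $f_m(\zeta^m)$ times a Gaussian binomial coefficient, which reduces to $\binom\lambda m$ modulo $\pi$. So this basis is orthogonal. The valuation $v(f_m)=\sum_{i=1}^mv(\zeta^i-1)$ is additive over the binary digits of $m$. By Lucas' theorem, $\Gamma$ is a tensor product of algebras $k[t][x]/(x^2-t^cx)$ with $c>0$. Thus, for every $P$, the algebra $\Gamma/t\Gamma$ is of the form $k[x_1,\dots,x_r]/(x_i^2)$. Let $\mathfrak m$ be its radical.

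Since $P=C_P(g)\times[P,g]$, we may assume that $C_P(g)=1$. Then $g$ has trace $1$ on $\cO P$. This trace equals $\prod(1+\eta)$, where $\eta$ runs over the lifted eigenvalues of $g$ on $\mathfrak m/\mathfrak m^2$. So no $\eta$ is $1$, and the elements $x-g(x)$ generate $\mathfrak m$. Hence $HH_0(\Gamma,\Gamma_g)$ is a cyclic $k[t]$-module. The trivial character maps it onto $k[t]$, so it is free.

\subsection{The principal block of $SL_2(2^n)$}

The simple modules are indexed by the proper subsets $I$ of $\ZZ/n\ZZ$, and the coordinates are the singletons. We use three known results.
\begin{itemize}
\item The map $\xi$ is bijective, and $X_I$ is the face on which, for each $j\in I$, we have $\xi_j=1$ if $j+1\notin I$ and $\xi_j=0$ otherwise. This restates the decomposition numbers in~\cite{bur}; compare~\cite{alp}.
\item $d^\chi_{II'}$ is the size of the symmetric difference of $I$ and $I'$~\cite{neb}.
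\item $k\La$ is given by a quiver with homogeneous relations, and the path from $\{j\}$ to $\emptyset$ and back is zero~\cite{kos}. Every projective indecomposable module has Loewy length $2n+1$~\cite{alp}.
\end{itemize}

By Lemma~\ref{lem:cube} each $\La_{0I}$ is cyclic, which gives (b). Lift the arrows between $\emptyset$ and $\{j\}$ to generators $y\in\La_{0j}$ and $y'\in\La_{j0}$. Then $y'y=2w$ with $w\in\La_{jj}$, and $w$ is a unit because $d^\chi_{0j}=1$. So we may take $x_j=yw^{-1}y'=2\ep_{X_j}e$, which gives (a).

Let $F^c$ be the filtration of $k\La$ induced by $v$, and $J$ the radical of $k\La$. We have $J^m\subseteq F^{m/2}$, and $F^c$ is orthogonal to $F^{c'}$ when $c+c'>n$. As $k\La$ is graded with socle in degree $2n$,
\[F^{m/2}\subseteq(J^{2n+1-m})^\perp=J^m.\]
Thus $\Gamma/t\Gamma$ is the algebra associated with the radical filtration, and is isomorphic to $k\La$. The isomorphisms compatible with the filtration and inducing the identity on $\Gamma/t\Gamma$ form a torsor under a unipotent group. So one of them commutes with $g$, which has odd order.

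Now $HH_0(\La,\La_g)$ is a summand of the free module on the $g$-twisted conjugacy classes. Hence $HH_0(k\La,k\La_g)$, and with it $HH_0(\Gamma,\Gamma_g)/t$, has dimension equal to the number of $g$-fixed characters. This number is also the rank of $HH_0(\Gamma,\Gamma_g)$, which is therefore torsion-free.

\subsection{The principal block of $J_1$}

Nebe~\cite{neb2} has calculated this order. We derive directly the properties that we need. Number the characters $1,\dots,8$, with degrees $1$, $77$, $77$, $77$, $133$, $133$, $133$, $209$. The non-trivial simple modules $a,b,c,s$ have dimensions $56,56,76,20$ and supports
\[X_a=\{3,5,6,8\},\quad X_b=\{4,5,7,8\},\quad X_c=\{2,6,7,8\},\quad X_s=\{3,4,5,8\}.\]
So $\xi$ is bijective. The block splits over $\ZZ_2[\omega]$, where $\omega$ is a primitive cube root of unity. The Frobenius automorphism acts as $\gamma=(a\,b)(3\,4)(6\,7)$ and preserves the $d^\chi_{ij}$.

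Since $\La_{ii}$ is local and self-dual, its elementary divisors in $W^{X_i}$ are $1$, $8$, and equally many $2$s and $4$s. It contains $4y$ whenever the entries of $y\in W^{X_i}$ have sum in $2W$. So the components of $e_i\Gamma e_i$ in degrees $0$, $1$, $2$ and $\geq3$ are $\langle\one\rangle$, a subspace $C_i=C_i^\perp$, the hyperplane $\one^\perp$, and $k^{X_i}$. Each $C_i$ is defined over $\FF_4$.

For $i\neq j$ put $Y_{ij}=\{\chi:d^\chi_{ij}=1\}$. We have the following rules.
\begin{enumerate}[(R1)]
\item $d^\chi_{ij}\in\{1,2,3\}$, and the value is $3$ exactly when $\La_{ij}\ep_\chi\subseteq\La_{ij}$. The sum $\sum_\chi(3-d^\chi_{ij})$ is even, and so is $d^\chi_{ij}+d^\chi_{jh}+d^\chi_{ih}$.
\item $Y_{ij}\cap Y_{ih}$ is never a singleton, even for $j=h$.
\item If $U=\sum_{i\neq0}U_i$, with $U_i\in W^{X_i}$, satisfies $[U,\La]\subseteq\La$, then each $U_i$ is constant modulo $2$.
\end{enumerate}
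For (R1), duality gives $\La_{ij}\cap K\La\ep_\chi=2^{3-d^\chi_{ij}}\La_{ij}\ep_\chi$. By duality and $*$, the lattice $\La_{ij}$ has equal index over the sum of these intersections and in the sum of its projections. The last claim is (\ref{eq:triangle}). For (R2), a generic element of $\La_{ij}\La_{ji}$ gives a vector with support $Y_{ij}$ lying in both $C_i$ and $C_j$. For (R3), $HH^1(\La)=0$ gives $U\in\La+Z(K\La)$, and the $\La_{ii}$ are local.

\begin{lem}\label{lem:five}
$d^5_{0a}=d^5_{as}=1$.
\end{lem}

\begin{proof}
Let $H=(C_2)^3\rtimes(C_7\rtimes C_3)$ be a Sylow normaliser, and write $\omega$ also for a non-trivial linear character of $H$. Choose $L\cong PSL_2(11)$ with $L\cap H\cong A_4$. By the character table, the principal block components $V$ of $\Ind_L^{J_1}1$ and $V'$ of $\Ind_H^{J_1}\omega$ have characters $\chi_1+\chi_2$ and $\chi_5+(\chi_2+\chi_6+\chi_7+\chi_8)$.

The other blocks have defect at most $1$. So the indecomposable module $\Ind_{A_4}^H1$, which has a Klein four vertex, is a summand of $V|_H$. Both characters take the value $6$ on involutions, so the complement is projective. The complement contains the character $\omega$, and hence the projective cover of $\omega$. The other composition factors of $kV$ are trivial, so this projective cover is a summand of $c|_H$. By Frobenius reciprocity for maps factoring through projectives, the projective cover of $c$ is a summand of $V'$.

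Its complement $T$ is a trivial source lattice with character $\chi_5$, and the dual of $T$ is isomorphic to its Frobenius twist. Embed $T$ in $K\La e\ep_5$ with $v(eT)=0$, and put $n_i=v(e_iT)$. Then $|n_i-n_j|\leq d^5_{ij}/2$ and $n_i-n_j\equiv d^5_{ij}/2$ modulo $\ZZ$. Duality negates the $n_i$, so $n_s=0$ and $n_b=-n_a$.

Homomorphisms between trivial source modules lift, so $\Hom(T,k)=0$. Hence $n_i=-d^5_{0i}/2$ for some $i\neq0$, necessarily $a$ or $b$. Thus $d^5_{0a}=|n_a-n_b|\leq3/2$, giving $d^5_{0a}=1$. Finally $kT$ is indecomposable, so $|n_s-n_i|=d^5_{si}/2$ for some $i\neq s$. This forces $d^5_{as}=1$.
\end{proof}

\begin{lem}\label{lem:exponents}
The sets $Y_{0a}$, $Y_{0b}$, $Y_{0c}$, $Y_{as}$, $Y_{bs}$ are as large as the supports allow, and $\La_{0s}$ is an indecomposable $R$-module.
\end{lem}

\begin{proof}
We use $\gamma$ freely. Applying (R2) to $Y_{0a}\cap Y_{0b}$ and to $Y_{sa}\cap Y_{sb}$ gives $d^8_{0a}=d^8_{as}=1$. As $\La_{sc}$ has rank one, $d^8_{sc}=3$. Then (R1) shows that $d^8_{ac}=d^6_{ac}=2$, and that $d^8_{0c}$ and $d^2_{0c}$ are odd. If $d^2_{0c}=3$, then $U=e_c\ep_2$ contradicts (R3). So $2\in Y_{0c}$.

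Suppose that $d^8_{0c}=3$. By (R2), $Y_{0c}=\{2,6,7\}$ and $6\notin Y_{0a}$, so $d^6_{0a}=3$ by (R1). Then $U=e_c\ep_{\{2,6,7\}}+e_a\ep_6+e_b\ep_7$ contradicts (R3). Hence $8\in Y_{0c}$, and (R2) gives $6\in Y_{0a}\cap Y_{0c}$. In particular $Y_{0c}=X_c$.

By (R1), $d^3_{0a}$ and $d^3_{as}$ are now odd, and $d^\chi_{0s}=2$ on $X_s$. So $\La_{0s}$ lies between the sum of its projections and twice that sum. It corresponds to a subspace $C\subseteq k^{X_s}$ which is self-dual for a diagonal form. The product $\La_{0a}\La_{as}$ gives a vector of $C$ with support $Y_{0a}\cap Y_{as}$.

If this support is $\{5,8\}$, then $C$ and $\La_{0s}$ split along $\{5,8\}\cup\{3,4\}$. Then (R3) is contradicted by $U=e_s\ep_{\{3,4\}}$ if $d^3_{as}=3$, and otherwise by $U=e_s\ep_{\{3,4\}}+e_a\ep_3+e_b\ep_4$. So the support is $\{3,5,8\}$. The two-dimensional self-dual space $C$ is then indecomposable, and so is $\La_{0s}$.
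\end{proof}

With Lemma~\ref{lem:cube} this proves (b). We have $C_a=\langle\one,y_a\rangle$, where $y_a$ has support $Y_{as}=\{3,5,8\}$ and $y_a(8)=1$. The vector $y_a$ is defined over $\FF_4$ and its entries sum to zero, so it takes each value in $\FF_4$ exactly once. Define $y_b$ similarly. Both lie in $C_s$, so $y_a(5)y_b(5)=1$ and hence $y_a(5)\neq y_b(5)$. Therefore
\begin{equation}\label{eq:noswap}
\text{no $\cO$-linear isomorphism $\cO\La_{aa}\to\cO\La_{bb}$ induces $\gamma$ on characters.}
\end{equation}

\begin{proof}[Proof of (a) for $J_1$]
The modules $\La_{0j}$, for $j=a,b,c$, are cyclic, so the $x_j$ may be chosen over $\ZZ_2[\omega]$. Then $x_a/2$ reduces to an $\FF_4$-rational vector of $C_a$ with no zero entry. Such a vector is constant on $X_a$. The same holds for $b$, and then for $c$ by orthogonality in $C_0$. After scaling, $x_j=2\ep_{X_j}e+4y$ with $y\in W^X$. Projective modules have dimension divisible by $8$, so $\tau(2\ep_{X_j}e)\in W$. Hence $\tau(4y)\in W$, and so $4y\in R$. Thus we may take $x_j=2\ep_{X_j}e$.
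\end{proof}

\begin{proof}[Proof of (c) for $J_1$]
Here $g=1$. Modulo inner derivations, a homogeneous derivation of $\Gamma$ is $\ad(t^m\sum_{i\neq0}u_i)$ with $u_i\in k^{X_i}$, where $t^mu_i$ preserves $e\Gamma e_i$. So $m\geq0$. For $m=0$ each $u_i$ is constant, by the description of the $\La_{0i}$. Thus the derivation is inner for $m=0$, and clearly also for $m\geq3$. The decomposition matrix has rank $5$ modulo $2$, so for $m=2$ we can subtract a central element to make all five components lie in $\one^\perp$. Again the derivation is inner.

Let $m=1$. For $j=a,b,c$ we have $u_j\in\one^\perp$, by (a) and the cyclicity of $\La_{0j}$. So we obtain an element of the three-dimensional space $Q=\prod_{j=a,b,c}\one^\perp/C_j$. We claim that if this element is zero then $u_s\in C_s$, so that the derivation is inner. We may assume that $u_a=u_b=0$. By duality $\La_{as}$ has elementary divisors $1,2,4$ in the sum of its projections. So $u_s$ restricts into $\langle\one,y_a\rangle$ on $\{3,5,8\}$, and likewise into $\langle\one,y_b\rangle$ on $\{4,5,8\}$. Thus $u_s$ is determined by its entries at $5$ and $8$. The solutions form a space of dimension at most two containing $C_s$, which proves the claim.

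Each $z\in C_0$ gives an inner derivation with $u_i=z|_{X_i}$. It remains to show that the resulting map $C_0/\langle\one\rangle\to Q$ is injective, and hence surjective. If $z$ maps to zero, then $z|_{X_i}\in C_i$ for all $i$. Using the rank of the decomposition matrix again, $z$ has a lift $\tilde z\in W^X$ with $2\tilde ze_i\in\La_{ii}$ for all $i$. So $2\tilde z\in Z(\La)$. The central characters are congruent modulo $4$, so $z$ is constant.
\end{proof}

This completes the proof of Proposition~\ref{prop:order}.

\section{Picard groups of standard blocks}\label{sec:pic}

\subsection{Blocks with normal defect group}

The strategy, as in~\cite{el20,liv,lm1}, is to control the image of the trivial lattice and then apply Weiss' criterion. Low degree Ext groups are used for this in~\cite{lm1}. We use the whole cohomology ring, together with the classical principle that a group without reflections can be recovered from its invariants.

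\begin{prop}\label{prop:normal}
If $N=P$ and $N'=P'$, then every invertible $A$-$A'$-bimodule $M$ is isomorphic to $A_\sigma$ with $\sigma$ standard.
\end{prop}

\begin{proof}
Put $L=M\otimes_{\cO P'}\cO$ and $\bar L=L/\pi L$. Then $\bar L$ is the image under the equivalence of the regular module $k_{\alpha'}E'$. It is semisimple and involves every simple module, and $P$ acts trivially on it. Its dimension is $n=\sum d_id_i'$, where $d_i$ and $d_i'$ are the dimensions of corresponding simple modules. By Cauchy--Schwarz, $n^2\leq|E||E'|$.

\emph{Step 1: diagonalising the action of cohomology.} The ring $H=H^*(P,k)$ is commutative and Cohen--Macaulay, and is polynomial modulo its nilradical. So its non-nilpotent elements are not zero divisors. The Chern classes of linear characters generate a polynomial subring with homeomorphic spectrum. An element $1\neq g\in E$ acts on $H^2(P,\ZZ)/2$ non-trivially, semisimply and with determinant $1$. So its fixed locus in $\Spec H$ has codimension at least two. Also the crossed product $H*E$ has centre $H^E$. The same holds for $H'=H^*(P',k)$.

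The functor $M\otimes_{\cO P'}-$ gives an $E'$-equivariant algebra homomorphism
\[\rho:H'\to\Ext^*_{kP}(\bar L,\bar L)=H\otimes\End_k(\bar L).\]
The algebra $\Ext^*_{kA}(\bar L,\bar L)$ is identified by $M$ with $H'*E'$, up to opposites, and is Morita equivalent to $H*E$. Comparing centres, $\rho$ maps $H'^{E'}$ isomorphically onto $H^E\otimes1$.

The map $\Spec H'\to\Spec H'^{E'}$ is an \'etale $E'$-torsor outside codimension two. It pulls back to a torsor over an open set $\Omega\subseteq\Spec H$ whose complement has codimension at least two. By Zariski--Nagata purity, $\Omega$ has the fundamental group of an affine space over $k$, which has no non-trivial quotient of odd order. So the torsor is trivial.

Its components give orthogonal idempotents $f_g$, for $g\in E'$, which have sum $1$ and act on $H\otimes\bar L$ over $\Omega$. They commute with $\rho(H')$ and are permuted regularly by $E'$. They extend to $\Spec H$, because $H$ is Cohen--Macaulay. They have degree zero, because the connected group $\mathbb G_m$ defining the grading fixes each component. So $f_g\in\End_k(\bar L)$, and $n\geq|E'|$.

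By symmetry $n\geq|E|$. Hence $n=|E|=|E'|$ and each $f_g$ has rank one. In a corresponding basis $\rho$ is diagonal, with entries $\rho_g:H'\to H$ permuted regularly by $E'$. Each $\rho_g$ is injective modulo nilpotents, since $H'$ is finite over $H'^{E'}$. So for $g\neq h$ there is $y\in H^2(P',\cO)$ whose reduction $\bar y$ makes $\rho_g(\bar y)-\rho_h(\bar y)$ a non-zero-divisor.

\emph{Step 2: $P$ acts on $L$ by scalars.} Suppose not, and let $j\geq1$ be maximal such that $P$ acts by scalars on $L/\pi^jL$. A matrix of finite order congruent to $1$ modulo $2\pi$ is trivial. Applying this to the action on $\End_\cO(L)$ shows that $2\in\pi^j\cO$. Modulo $\pi^{j+1}$, an element $u\in P$ acts on $\End_\cO(L)$ as $1+\pi^j\ad\theta(u)$, where $\theta:P\to\End_k(\bar L)/k$ is a non-zero homomorphism.

Take $g\neq h$ and $y$ as above. The image of $y$ in $H^2(P,\End_\cO(L))$ reduces modulo $\pi^j$ to a matrix $y_j$ over $H^2(P,\cO/\pi^j)$. The obstruction to lifting $y_j$ modulo $\pi^{j+1}$ must vanish. It is
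\[\beta(y_j)+[\theta,\rho(\bar y)],\]
where $\beta$ is the entrywise connecting map for trivial coefficients.

The $(g,h)$ entry of $y_j$ vanishes modulo $\pi$, so it comes from $H^2(P,\pi\cO/\pi^j\cO)$. The map $\pi\cO/\pi^{j+1}\cO\to\pi\cO/\pi^j\cO$ is a surjection of $\FF_2$-spaces and so splits. Hence $\beta$ kills this entry. We obtain $\theta_{gh}\cdot(\rho_h(\bar y)-\rho_g(\bar y))=0$, and so $\theta_{gh}=0$.

Thus $\theta(u)$ is diagonal. It is fixed modulo scalars by $E'$, which has odd order and permutes the diagonal entries transitively. So $\theta=0$, a contradiction.

\emph{Step 3.} The character by which $P$ acts on $L$ is $E$-invariant. Twisting by it is a standard automorphism of $A$, so we may assume that it is trivial. By Theorem~\ref{thm:weiss}, $M$ is a permutation module for $P\times P'$. It is free of rank $n$ on each side, so $|P|=|P'|$. Since $P$ acts trivially on $L$, each point stabiliser is the graph of an isomorphism $P'\to P$. Now apply Lemma~\ref{lem:clifford}.
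\end{proof}

\subsection{The general case}

Let $\hat\La=\End_R(e\La)$, acting on the right, so that $\La\subseteq\hat\La\subseteq K\La$. By duality $\La e=\Hom_R(e\La,R)$. Hence the $d^\chi_{0i}$, and so the valuation $v$ on $K\La$, depend only on the $R$-modules $\La_{0i}$. Also $\hat\La e=\La e$, and $\hat\La$ is $*$-stable.

\begin{lem}\label{lem:hat}
We have $\hat\La/J(\hat\La)=\La/J(\La)$, and $v>0$ on $J(\hat\La)$.
\end{lem}

\begin{proof}
The $\La_{0i}$ have local endomorphism rings and distinct supports, which gives the first claim. Let $x\in e_i\hat\La e_j$ with $i\neq j$. Then $xx^*$ is a non-unit of the local order $e_i\hat\La e_i\subseteq K^{X_i}$. So $2v(x)=v(xx^*)>0$.
\end{proof}

We shall use a standard lifting principle. Let $M_1$ and $M_2$ be filtered bimodules over filtered orders such as $\La$, and suppose that $\Ext^1(\gr M_1,\gr M_2)=0$ over the graded enveloping algebra. Then every degree zero homomorphism $\gr M_1\to\gr M_2$ lifts to a filtered homomorphism $M_1\to M_2$. To see this, lift a graded free resolution of $\gr M_1$ to a filtered resolution of $M_1$, and correct a lift of the homomorphism one degree at a time. The process converges because $\cO$ is complete.

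\begin{prop}\label{prop:Etrivial}
Every invertible $A_1$-$A_1'$-bimodule is isomorphic to $(A_1)_\psi$ with $\psi$ standard.
\end{prop}

\begin{proof}
The bimodule is given by an isomorphism $\psi:\La'\to\La$, which we may assume matches the chosen idempotents. It preserves supports, and so maps $R'$ to $R$. By Propositions~\ref{prop:order}(a) and~\ref{prop:normal}, it maps group elements of $R'$ to scalar multiples of group elements of $R$. The coordinates are the simple modules $j\neq0$ with $2\ep_{X_j}e\in R$, so $\psi$ matches coordinates.

The elements of $P'$ are central in $\La'$. As the central characters of each $B_0(\cO S_i)$ are congruent modulo $4$, the only group elements of $R$ which come from $Z(\La)$ are those of $P$. So $\psi$ maps $P'$ to $P$, up to a linear character.

Join two coordinates $j,j'$ if $X_j\cap X_{j'}$ is not a support, and direct this edge towards $j'$ if $X_{j'}\setminus X_j$ is a support. The components of this graph correspond to the simple factors. They are an undirected edge for $SL_2(4)$, a directed $n$-cycle for $SL_2(2^n)$ with $n\geq3$, and an undirected triangle for $J_1$. So $\psi$ matches equal factors, and acts on the coordinates of each $SL_2(2^n)$ as a field automorphism does.

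On a factor $J_1$, $\psi$ must preserve $X_s$, so it acts on characters as $1$ or $\gamma$. Projecting onto the characters which are trivial on the other factors, (\ref{eq:noswap}) excludes $\gamma$.

After composing with a standard isomorphism, we may thus assume that $\psi$ is an automorphism fixing all characters and all $e_i$. It is conjugation by some $U=\sum U_i$ with $U_i\in K^{X_i}$, and we may take $U_0=e$. Then $U\in\hat\La^\times$. Scaling the $U_i$, we get $v(U-1)>0$ by Lemma~\ref{lem:hat}. So the bimodule $\La U$ has $\gr(\La U)=\Gamma$. By Proposition~\ref{prop:order}(c), the identity of $\Gamma$ lifts to a bimodule isomorphism $\La\to\La U$. Hence $\psi$ is inner.
\end{proof}

\begin{thm}\label{thm:iso}
Every invertible bimodule between standard blocks $A$ and $A'$ is isomorphic to $A_\sigma$ for a standard isomorphism $\sigma:A'\to A$.
\end{thm}

\begin{proof}
By Lemma~\ref{lem:clifford} and Proposition~\ref{prop:Etrivial}, it suffices to show that the restriction of the bimodule $M$ to $N\times N'$ has an invertible summand. For this we may assume that $E\leq\Out_0(N)$ and $E'\leq\Out_0(N')$, and replace $A$ and $A'$ by the Morita equivalent crossed products $\La*E$ and $\La'*E'$.

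By Proposition~\ref{prop:order}(a), $eAe=R*E$ is a standard block with normal defect group, since $E$ acts faithfully on $P$ and the coordinates taken together. By Lemma~\ref{lem:odd}, $eMe'$ is an invertible $eAe$-$e'A'e'$-bimodule. Proposition~\ref{prop:normal} allows us to identify $e'A'e'$ with $eAe$, $R'$ with $R$ and $E'$ with $E$, in such a way that $eMe'=eAe$. Then $eM\cong e'A'$ as $eAe$-$A'$-bimodules.

As $M$ is a progenerator for $A$, the left $R$-modules $eM$ and $eA$ have the same indecomposable summands. So the $\La_{0i}$ and the $\La'_{0j}$ agree up to order and isomorphism. Identify $e\La$ with $e'\La'$ accordingly. This identifies $\hat\La$ with $\hat\La'$, preserving $v$, and $eA=eAe\otimes_Re\La$ with $e'A'$. Now
\[\hat A=\End_{eAe}(eA)=\bigoplus_{g\in E}\hat\La u_g\]
contains both $A$ and $A'$ as $E$-graded suborders. Extend $v$ to $\hat A$ by $v(\sum x_gu_g)=\min v(x_g)$. Since $|E|$ is odd, Lemma~\ref{lem:hat} shows that $\hat A/J(\hat A)=A/J(A)$ and that $v>0$ on $J(\hat A)$.

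Multiplication embeds $M$ in $\Hom_{eAe}(eA,eM)=\hat A$ as an $A$-$A'$-bimodule. Since $M$ is projective over $A$, this embedding induces $\hat A\otimes_AM\cong\hat A$. Hence $M=AU$ for some $U\in1+J(\hat A)$. As $A'$ is the ring of $A$-endomorphisms of $M$, we also have $M=UA'$. Since $v(U-1)>0$, we obtain
\[\gr M=\gr A=\gr A'\]
inside $\gr\hat A$. In particular $\gr\La'=\gr\La=\Gamma$, and $\gr M=\bigoplus_g\Gamma u_g$.

By Proposition~\ref{prop:order}(c), $\Ext^1(\gr M,\gr M)=0$ for $\Gamma$-$\Gamma$-bimodules. So the projection of $\gr M$ onto $\Gamma$ lifts to a filtered endomorphism of $M$ as a $\La$-$\La'$-bimodule, which by completeness can be taken idempotent. Its image $M_1$ has $\gr M_1=\Gamma$. Hence $M_1$ is free of rank one on each side, and so is invertible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(ii) and of uniqueness in (i)]
Uniqueness and the equality $\Pic(A)=\cL(A)$ follow at once from Theorem~\ref{thm:iso}. If a standard automorphism of $A$ is inner, then its restriction to $A_1$ lies in $E$, by the Krull--Schmidt theorem. By Lemma~\ref{lem:clifford} it is then conjugation by some $u_g$. So $\Pic(A)$ is the group of standard automorphisms modulo $E$.

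A standard automorphism of $A_1$ extends to one of $A$ exactly when it lies in $N_\Sigma(E)_\alpha=\Hom(P,\cO^\times)^E\rtimes N_{\Out(N)}(E)_\alpha$. The extensions of the identity form the group $\Hom(E,k^\times)$. Since $P=C_P(E)\times[P,E]$, this gives the exact sequence.
\end{proof}

\section{Blocks with abelian defect groups of arbitrary rank}\label{sec:all}

Say that a block is of \emph{standard type} if it is Morita equivalent to a standard block. This class is closed under tensor products. It contains the nilpotent and the inertial blocks with abelian defect groups, by the structure theory of nilpotent blocks and of blocks with normal defect group (see~\cite{lin}). Morita equivalences preserve the isomorphism type of abelian defect groups~\cite{bes}. So it remains to show that every block with abelian defect groups is of standard type.

\subsection{Odd index and central units}

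The first lemma follows K\"ulshammer's crossed product method~\cite{kul}.

\begin{lem}\label{lem:oddindex}
Let $H\lhd G$ have odd index, and let $B$ be a block of $G$ covering a block $b$ of $H$ of standard type. Then $B$ is of standard type. If the given equivalence for $b$ has linear source, then so does the resulting one for $B$.
\end{lem}

\begin{proof}
By the Feit--Thompson and Fong--Reynolds theorems, we may assume that $|G:H|=\ell$ is prime and that $b$ is stable. Then $\cO G\cdot b$ is Morita equivalent to a strongly $\ZZ/\ell\ZZ$-graded algebra $\mathcal A$ whose identity component is a standard block $A$. By Theorem~\ref{thm:iso} there is a unit $x$ of degree $1$ which induces a standard automorphism $\sigma$ of $A$. Then $x^\ell=yz$, with $y\in\hat E$ and $z\in Z(A)^\times$.

As $\sigma$ fixes $x^\ell$ and commutes with conjugation by $y$, it multiplies $y$ and $z$ by inverse elements of $k^\times$. Since $Z(A)$ is local, these scalars are $1$. By Hensel's lemma $z$ has a $\sigma$-fixed central $\ell$th root, so we may assume that $x^\ell=y$.

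Then $\langle\hat E,x\rangle$ is a central extension by $k^\times$ of a group $F$ of odd order, and $\mathcal A$ is a crossed product of $A_1$ with $F$. The image of $F$ in $\Sigma$ is conjugate into $\Out(N)$, by the Schur--Zassenhaus theorem. Fong's reductions, applied to the kernel of the action of $F$, show that each block of $\mathcal A$ is of standard type.

On restriction to $H\times N$, each indecomposable summand of the new bimodule is a summand of the old one, twisted by elements of $G$ and of $\Sigma$. All the indices are odd, so the last claim follows.
\end{proof}

Let $\mu$ be the group of $2$-power roots of unity in $\cO$.

\begin{lem}\label{lem:units}
For a standard block $A$, the central units of $2$-power order are the elements of $\mu\times C_P(E)$.
\end{lem}

\begin{proof}
Let $z$ be such a unit, and $\langle c\rangle$ a cyclic group of the same order. The standard block $A\otimes\cO\langle c\rangle$ has an automorphism which fixes $A$ and sends $c$ to $zc$. By Theorem~\ref{thm:iso} it agrees on the centre with a standard automorphism. Hence $zc\in\mu\times C_P(E)\times\langle c\rangle$.
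\end{proof}

Let $b$ be a block of a finite group $L$, with abelian defect group $Q$. Call the generator $r$ of a cyclic $2$-group acting on $L$ \emph{admissible} if it stabilises $b$, centralises $Q$, and $\Br_{Q\times\langle r\rangle}(b)\neq0$. Then the block $\tilde b$ of $L\rtimes\langle r\rangle$ covering $b$ has the abelian defect group $Q\times\langle r\rangle$.

\begin{lem}\label{lem:finiteorder}
If $r$ is admissible and $\tilde b$ is of standard type, then $r$ acts on $b$ as conjugation by a unit of finite order.
\end{lem}

\begin{proof}
Let $\theta$ be the automorphism of $\tilde b$ given by a faithful linear character of $\langle r\rangle$. No non-trivial power of $\theta$ fixes a character of height zero, so $\theta$ has order $|r|$ in $\Pic(\tilde b)$. Also $\theta$ is trivial modulo $\pi$.

Let $\sigma$ be a corresponding standard automorphism of a standard block $A$. Its reduction modulo $\pi$ is inner. So, after adjusting by an element of $E$, its component in $\Out(N)$ acts trivially on $kP$ and on the simple $A_1$-modules, and is trivial. As its class has $2$-power order, $\sigma$ is the twist by an $E$-invariant character $\lambda$ of $P$, of order $|r|$.

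Choose $u\in C_P(E)$ with $\lambda(u)$ of order $|r|$. It gives a central unit of $\tilde b$ of finite order which is an eigenvector for $\theta$. A suitable power $a$ of this unit lies in the component $br$ of $\tilde b$. Then $ra^{-1}\in b$ is the required unit.
\end{proof}

\subsection{Quasisimple groups}

The following is~\cite[Theorem 6.1]{ekks}, with the additional information contained in its proof. For (b) compare~\cite[Section 2]{el24}, and for (c) compare~\cite[Section 3]{zz}.

\begin{thm}\label{thm:ekks}
Let $b$ be a non-nilpotent $2$-block of a quasisimple group $L$, with abelian defect groups. Then one of the following holds.
\begin{enumerate}[(a)]
\item $b$ is the principal block of $SL_2(2^n)$, $J_1$ or ${}^2G_2(q)$, or the block of $Co_3$ with defect group $(C_2)^3$.
\item The hyperfocal subgroup of $b$ is a Klein four group.
\item $L=\mathbf G^F/Z$, with $\mathbf G$ simple and simply connected and $Z$ central, and for a regular embedding $\mathbf G\to\tilde{\mathbf G}$ the block $b$ is covered by a nilpotent block of $\tilde L=\tilde{\mathbf G}^F/Z$.
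\end{enumerate}
\end{thm}

\begin{prop}\label{prop:qs}
Such a block $b$ is of standard type, and every admissible $r$ acts on $b$ as conjugation by a unit of finite order.
\end{prop}

\begin{proof}
In case (a), $b$ is standard or has defect group $(C_2)^3$. It is then of standard type by the rank three classification (see~\cite[Section 5]{el20}). An automorphism of $SL_2(2^n)$ centralising a Sylow $2$-subgroup is inner, and the other groups have outer automorphism group of odd order. So $r$ acts as an element of $L$.

In case (b), $\tilde b$ has the same hyperfocal subgroup as $b$. By~\cite[Section 6]{hzz}, a block with abelian defect groups and Klein four hyperfocal subgroup is Morita equivalent to $\cO(A_4\times T)$ or $B_0(\cO(A_5\times T))$, for an abelian $2$-group $T$. So $b$ and $\tilde b$ are of standard type, and Lemma~\ref{lem:finiteorder} applies.

In case (c) we use an argument of Zhang and Zhou~\cite{zz}. By~\cite{puig}, a block of a normal subgroup covered by a nilpotent block is inertial. So it suffices, by Lemma~\ref{lem:finiteorder}, to show that $\tilde b$ is covered by a nilpotent block.

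Choose the regular embedding so that the automorphisms of $L$ extend to $\tilde L$. Enlarging the order of $r$ if necessary, we may assume that $r$ acts on $\tilde L$. Let $H/L$ be the odd part of the stabiliser of $b$ in the abelian group $\tilde L/L$. Nilpotency passes both ways across normal subgroups of $2$-power index, and the blocks of $H$ covering $b$ differ by linear characters. So all blocks of $G=H\rtimes\langle r\rangle$ covering $b$ are nilpotent.

As $r$ is admissible, one of them has the abelian defect group $T=Q\times\langle r\rangle$. Its Brauer correspondent in $LN_G(T)$ has trivial inertial quotient, and so is nilpotent. It covers the block $\tilde b$ of the normal subgroup $LT=L\rtimes\langle r\rangle$.
\end{proof}

\subsection{Proof of the main results}

\begin{proof}[Proof of Theorem~\ref{main}(i)]
By the Fong and K\"ulshammer--Puig reductions we may assume that $B$ is a reduced block of $G$ (see~\cite[Section 2]{zz}). This means that every block of a normal subgroup covered by $B$ is stable, and is nilpotent only if that subgroup lies in $Z(G)O_2(G)$. Then
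\[F=F^*(G)=O_{2'}(Z(G))\,O_2(G)\,L_1\cdots L_m,\]
where the $L_i$ are the components and $O_2(G)\leq D$. Let $b$ and $b_i$ be the blocks of $F$ and $L_i$ covered by $B$. No $b_i$ is nilpotent.

\emph{Step 1: $b$ is of standard type.} By Proposition~\ref{prop:qs}, the block $\cO O_2(G)\otimes\bigotimes_ib_i$ is Morita equivalent to a standard block $A(N,E,\alpha)$. The block $b$ is obtained from it by factoring out a central $2$-subgroup $Y$, no non-trivial element of which acts as a scalar. By Lemma~\ref{lem:units}, after twisting by a linear character, $Y$ corresponds to a subgroup of $C_P(E)$. So $b$ is Morita equivalent to $A(N/Y,E,\alpha)$.

Changing notation, we write this standard block as $\cO P_0\otimes A_0$, where $P_0$ is the group of $E$-fixed points in its abelian factor and $A_0$ is standard. We identify its centre with $Z(b)$.

\emph{Step 2: removing a quotient of odd order.} The defect group $D\cap L_i$ of $b_i$ is not central in $L_i$, so $C_G(D)$ normalises $L_i$. Hence $C_G(D)$ lies in the normal subgroup $H_0$ of elements which centralise $O_2(G)$ and normalise each $L_i$. By the Frattini argument, $G/H_0$ is a quotient of the inertial quotient of $B$, and so has odd order. The group $H_0/F$ embeds in $\prod\Out(L_i)$. Thus $G/F$ is solvable. Since all covered blocks are stable, $\bar D=DF/F$ is a Sylow $2$-subgroup of $G/F$~\cite[Lemma 2.4]{ard}.

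Each $r\in D$ is admissible for each $b_i$, since $\Br_D(b_i)\neq0$. By Proposition~\ref{prop:qs}, $r$ acts on each $b_i$, and hence on $b$, as conjugation by a unit of finite order. Let $H\lhd G$ consist of the elements acting as inner automorphisms on $b$. Then $FD\leq H$, so $|G:H|$ is odd. By Lemma~\ref{lem:oddindex} it suffices to treat the blocks of $\mathcal B=\cO H\cdot b$.

\emph{Step 3: splitting off $b$.} As in Dade's theory~\cite{dade}, the centraliser of $b$ in $\mathcal B$ is a crossed product of $Z(b)$ with $\bar H=H/F$, with trivial action. Its homogeneous units form a central extension of $\bar H$ by $Z(b)^\times$, with class $\kappa$, say.

If $r\in D$ acts on $b$ as the unit $x$ of finite order, then $r$ commutes with $x$. So $rx^{-1}$ is a homogeneous unit of finite order lying over $rF$. Moreover the preimage of $\bar D$ in the extension is abelian. Indeed, the block of $FD$ covering $b$ has defect group $D$, so its characters have height zero~\cite{km}. They therefore restrict irreducibly to $F$, and the centraliser of $b$ acts on each of them by scalars.

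By Lemma~\ref{lem:units}, the restriction of $\kappa$ to $\bar D$ thus comes from $T=k^\times\times\mu\times P_0$. The group $Z(b)^\times/T$ is uniquely divisible by odd integers, so restriction to $\bar D$ is injective on cohomology with these coefficients. Hence $\kappa$ itself comes from $H^2(\bar H,T)$.

It follows that there is a finite group $\hat H$ of homogeneous units which is a central extension of $\bar H$ by $C\times\mu\times P_0$, with $C\leq k^\times$. This group is solvable and has abelian Sylow $2$-subgroups. Let $\mathcal C$ be the quotient of $\cO\hat H$ in which $C\times\mu$ is identified with the corresponding scalars. Then
\[\mathcal B\cong b\otimes_{\cO P_0}\mathcal C,\]
and this algebra is Morita equivalent to $A_0\otimes\mathcal C$.

By transfer, $\mu\cap[\hat H,\hat H]=1$. So, enlarging $\cO$ if necessary, we can twist by a linear character of $\hat H$ to identify $\mathcal C$ with a sum of blocks of $\hat H/\mu$. This solvable group has abelian Sylow $2$-subgroups, and so has a $2$-nilpotent normal subgroup of odd index. By Lemma~\ref{lem:oddindex} its blocks are of standard type. Hence so are those of $A_0\otimes\mathcal C$.
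\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:principal}]
Let $G$ have abelian Sylow $2$-subgroups. We may assume that $O_{2'}(G)=1$. By~\cite{wal}, $G$ has a normal subgroup of odd index which is a direct product of an abelian $2$-group and groups $SL_2(2^n)$, $J_1$, ${}^2G_2(q)$ and $PSL_2(q)$, the last with $q\equiv\pm3\pmod8$. The principal block of $PSL_2(q)$ is Morita equivalent to that of $A_4$ or $A_5$ by a trivial source bimodule~\cite{cekl}. The same holds for ${}^2G_2(q)$ and $\Aut(SL_2(8))$, by~\cite[Example 3.3]{oku}.

By Lemma~\ref{lem:oddindex}, $B_0(\cO G)$ is therefore Morita equivalent to a standard block by a linear source bimodule. Linear source equivalences are closed under composition and inverses~\cite{bkl}, so the result follows from Theorem~\ref{thm:iso}.
\end{proof}

\end{document}
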